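# Quantum Inference under Memory Constraints: A Square-Root Law for the Holevo Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A learner receives $n$ copies of a quantum state one at a time. From one copy to the next it may keep any amount of classical data, but only $k$ qubits. We determine how large $k$ must be for this learner to match one that measures all copies jointly. For every model with $M$ parameters, the Holevo Cramér–Rao bound can be approached with $\tilde O(\sqrt M+M/\log n)$ qubits. For the model of all $d$-dimensional states, this many are needed to come within a constant factor of it. As an application, tomography to trace distance $\varepsilon$ with the optimal $O(d^2/\varepsilon^2)$ copies takes $\tilde\Theta(d+d^2/\log(1/\varepsilon))$ qubits. The tildes hide powers of $\log\log n$ and of the logarithm of the size and condition number of the model.

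The lower bound rests on chi-square contraction and a decoupling argument across time scales. The protocol uses meters that are squeezed very weakly at many time scales. In particular, the memory required falls as the requested precision rises.

## I. Introduction

The best precision with which several parameters of a quantum state can be estimated is given by the Holevo bound [2]. Reaching it generally takes a joint measurement of many copies, and measuring the copies separately can cost a factor of the dimension $d$ [4], [5].

A joint measurement need not hold all copies at once, since it can be run on a stream with a small coherent register. The natural implementations keep one oscillator for each of the $M$ parameters or, for tomography, a block of $d^2\approx M$ copies. This suggests that the memory must grow linearly in $M$. We show that for long streams the correct order is $\sqrt M$.

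### A. Memory-constrained inference framework

**Definition 1 ($k$-qubit protocol).** The protocol has a memory of dimension $2^k$, initially in a fixed pure state. In step $t\in[n]$ it applies an instrument to the memory and the $t$-th copy, producing a classical outcome $Y_t$ and a new memory state. The instrument may depend on $Y_1,\dots,Y_{t-1}$ and may use any workspace. The output is a function of $Y=(Y_1,\dots,Y_n)$.

We consider two tasks.

*Local estimation.* A model is a family $\rho_\theta=\rho+\sum_{a=1}^M\theta_a\dot\rho_a$, where $\rho$ has full rank and the $\dot\rho_a$ are linearly independent, traceless and Hermitian. Let $p_\theta$ be the law of $Y$ and $H$ its Fisher information at $\theta=0$, so that $\chi^2(p_\theta,p_0)=\theta^TH\theta+o(|\theta|^2)$. The *cost* of the protocol is $n\operatorname{tr}H^{-1}$. A positive definite weight matrix can be absorbed into the parametrization. Every measurement has cost at least the Holevo bound
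$$C_{\rm H}=\min_X\ \operatorname{tr}\operatorname{Re}Z+\|\operatorname{Im}Z\|_*,\qquad Z_{ab}=\operatorname{tr}(\rho X_aX_b),$$
where the $X_a$ are Hermitian, $\operatorname{tr}\rho X_a=0$ and $\operatorname{tr}\dot\rho_aX_b=\delta_{ab}$. For a minimizer $X$, the *condition number* $\kappa\ge1$ is the maximum of $\|v\cdot X\|/\sqrt{C_{\rm H}}$ and $\sqrt{C_{\rm H}}\,\|v\cdot\dot\rho\|_*$ over unit vectors $v\in\mathbb R^M$.

In the *full model*, $\rho=\tau:=I/d$ and the $\dot\rho_a$ form an orthonormal basis of the traceless Hermitian matrices. Here $M=d^2-1$, $C_{\rm H}=M/d$ and $\kappa\le d$.

*Tomography.* For every state $\rho$, the output must be within trace distance $\varepsilon$ of $\rho$ with probability at least $2/3$. Without a memory constraint this takes $\Theta(d^2/\varepsilon^2)$ copies [8].

Our question is the following.

> *How many qubits of memory are needed to attain the unconstrained optimum in these tasks?*

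### B. Summary of our results and techniques

Table I gives the answer. The formal statements are Theorems 12 and 13.

**Table I.** Qubits of memory, up to constants. Here $w=2M\kappa/\eta$ and $n\ge w^C$. The first lower bound is for the full model and cost $O(C_{\rm H})$.

| Task | Sufficient | Necessary |
|---|---|---|
| Cost $(1+\eta)C_{\rm H}$ | $\sqrt M\log^2w+\dfrac{M\log^3w}{\log n}$ | $\dfrac{\sqrt M}{\log^3(M\log n)}+\dfrac M{\log n}$ |
| Tomography with $O(d^2/\varepsilon^2)$ copies | $d\log^2d+\dfrac{d^2\log^3d}{\log(1/\varepsilon)}$ | $\dfrac d{\log^3(d\log(1/\varepsilon))}+\dfrac{d^2}{\log(d/\varepsilon)}$ |

Our starting point is the method of Acharya, Canonne and Tyagi [1]. They describe an information constraint by how much it contracts chi-square distances near a nominal distribution. Learning is then governed by the nuclear norm of a positive semidefinite matrix, and mixtures by a *decoupled* fluctuation involving two independent replicas. We use both ideas.

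Without memory, $\|H\|_*$ is a sum over copies. Memory adds cross terms, which we write as a decoupled quadratic form. If the memory carries $I_j$ bits across a given moment at time scale $2^j$, that scale contributes about $\sqrt{I_j}$, and $\sum_jI_j\lesssim k$. So memory increases $\|H\|_*$ by a factor of at most about $\sqrt{k\log n}$.

The dependence on $n$ is real. Our protocol squeezes its meters slightly at each of $L$ scales. The squeezing adds up linearly, while the entanglement is quadratic in the amount per scale. It therefore needs only $\tilde O(M/L+L)$ qubits.

The main lower bound shows that this saving stops near $L=\sqrt M$. We plant a favorable fluctuation at every scale around one random moment. A decoupled chi-square computation shows that the planting is undetectable. The leaks through the memory at different scales must then multiply, and their product cannot exceed $2^k$.

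### C. Prior and related work

The Holevo bound is asymptotically attainable [3]. The closest construction to ours is that of Tsang [6], who couples the copies to bosonic ancillas and measures the ancillas at the end. Such meters go back to Arthurs and Kelly [7]. We know of no earlier scheme for general models whose memory is sublinear in $M$.

For tomography, single-copy measurements need $\Theta(d^3/\varepsilon^2)$ copies [9]. Measuring $t\le d^2$ copies at a time, with no memory between blocks, takes $\Theta(d^3/(\sqrt t\,\varepsilon^2))$ copies for all small $\varepsilon$. This was shown in a restricted range, up to logarithms, by Chen, Li and Liu [10], and in full by Pelecanos, Spilecki and Wright [11] and Keskin et al. [12]. Taking $t=d^2$ gives optimal tomography with $O(d^2\log d)$ qubits, the best previous bound we know of.

At $\varepsilon=2^{-d}$ our protocol needs only $O(d\log^3d)$ qubits. By [12], a block protocol storing copies in that many qubits needs $\Omega(d^{5/2}/(\varepsilon^2\log d))$ copies. Thus persistent memory is polynomially stronger than block measurement.

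Lower bounds against persistent memory are known for Pauli estimation and for purity and stabilizer testing [13]. They decay polynomially in $2^k$ and become trivial once the memory holds a few copies, a barrier pointed out in [10].

We borrow several further tools. Replacing a memory by the maximally mixed state is standard [14], as is revealing random coordinates until further revelations change little [15]. The second-moment method for mixtures is Ingster's, and it was applied to planted paths in trees in [16]. Truncation and sequential preparation of matrix product states are from [17].

### D. Organization

Section II collects preliminaries. Section III proves an auxiliary contraction bound for short streams, and Section IV proves the main lower bound. Section V gives the protocol, and Section VI applies these results to the two tasks. Two technical proofs are in the appendices.

## II. Notation and preliminaries

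We write $\log$ for the base-2 logarithm, and $C,c>0$ for universal constants that may change from line to line. As an index, $c$ denotes a cut in the stream. The operator, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. Entropy $S$ and relative entropy $D$ are in nats. Sums over outcomes are integrals when the outcomes are continuous.

A random vector $\xi$ is *$s$-subgaussian* if $\mathbb Ee^{\langle v,\xi\rangle}\le e^{s|v|^2/2}$ for all $v$. In dimension $M$ this implies $\mathbb E\xi=0$, $\mathbb E|\xi|^2\le sM$, and $\mathbb Ee^{\alpha|\xi|^2}\le(1-2\alpha s)^{-M/2}$ for $0\le2\alpha s<1$.

Let $\mathsf F_{st}$ swap copies $s$ and $t$. Let $\Pi_\lambda$ be the Schur–Weyl projectors on $m$ copies, and give $\lambda$ the probability $\operatorname{tr}(\Pi_\lambda\tau^{\otimes m})$.

**Fact 2.**

(a) [18] The operator $\sum_{s\le m}\mathsf F_{s,m+1}$ commutes with $\Pi_\lambda\otimes I$, and its eigenvalues on the range of that projector are at most $\lambda_1$.

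(b) [19] The diagram $\lambda$ is distributed as the RSK shape of a uniform word in $[d]^m$. Changing one letter changes $\lambda_1$ by at most 1 and each $\lambda_i$ by at most 2. Moreover $|\mathbb E\lambda_i-m/d|\le2\sqrt m$.

(c) [11] Keyl's measurement on $m$ copies has permutation-invariant effects and returns $\lambda$ and a unitary $U$. On input $\tau^{\otimes m}$, $U$ is Haar distributed and independent of $\lambda$. There is a vector $\lambda'$, determined by $\lambda$, with $\sum_i\lambda_i'=m$ and $|\lambda'_i-\lambda_i|\le d$, such that $\hat\rho=U\operatorname{diag}(\lambda')U^\dagger/m$ is unbiased for every $\rho$.

(d) [20] A function on $U(d)$ that is $a$-Lipschitz in Frobenius norm is, after centering, $Ca^2/d$-subgaussian under Haar measure.

## III. Decoupled states and a first contraction bound

In this section and the next we work in the full model. Let $E_y$ be the effect of the record $y$, and put $\psi^y=E_y/\operatorname{tr}E_y$. Under input $\tau^{\otimes n}$ we have $p(y)=\operatorname{tr}E_y/d^n$ and $\mathbb E\psi^Y=\tau^{\otimes n}$. Subscripts on $\psi^y$ denote marginals. Differentiation gives $\partial_a\ln p(Y)=d\operatorname{tr}(\dot\rho_a\Sigma)$, where $\Sigma=\sum_t(\psi^Y_t-\tau)$. Hence
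$$\|H\|_*=d^2\,\mathbb E\|\Sigma\|_F^2.\tag{1}$$

**Proposition 3.** Every $k$-qubit protocol on $n$ copies satisfies $\mathbb E\|\Sigma\|_F^2\le n\big(1+27\sqrt{k\ln(en)}\big)$.

Recording which Kraus operator acted in each step can only increase $H$, so we may assume that this is done. The effect of a prefix $y_{\le c}$ is then $A^\dagger A$ for a linear map $A$ into the memory. Therefore
$$\operatorname{rank}E_{y_{\le c}}\le2^k,\qquad\sum_{y_{>c}}E_y=E_{y_{\le c}}\otimes I.\tag{2}$$

**Definition 4 (Decoupled state).** The decoupled state at cut $c$ is $\omega^c=\mathbb E[\psi^Y_{\le c}\otimes\psi^Y_{>c}]$. For $t>c$, let $I_{c,t}$ be the relative entropy of its marginal on the copies $[c]\cup\{t\}$ to the maximally mixed state.

**Lemma 5.** For every $c$, $\sum_{t>c}I_{c,t}\le k\ln2$.

*Proof.* Let $\omega_x$ be the same average conditioned on $Y_{\le c}=x$. By (2), its two marginals are $\sigma_x=E_x/\operatorname{tr}E_x$ and $\tau^{\otimes(n-c)}$. It is separable, so its entropy is at least that of the second marginal. Thus
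$$D(\omega_x\|\sigma_x\otimes\tau^{\otimes(n-c)})\le S(\sigma_x)\le k\ln2.$$
Joint convexity gives $D(\omega^c\|\tau^{\otimes n})\le k\ln2$.

Both marginals of $\omega^c$ are maximally mixed. So this divergence equals $(n-c)\ln d-S(\{c+1,\dots,n\}\mid[c])$, while $I_{c,t}=\ln d-S(t\mid[c])$. Strong subadditivity finishes the proof. ∎

**Lemma 6.** Let $\omega$ be a state on $m+1$ copies whose marginal on the first $m$ is maximally mixed. Let $J=\sum_{s\le m}(\mathsf F_{s,m+1}-1/d)$. Then $\operatorname{tr}(\omega J)\le5\sqrt{m\,D(\omega\|\tau^{\otimes(m+1)})}$.

*Proof.* Let $p$ and $q$ be the laws of the outcome $j$ of measuring $J$ in $\omega$ and in $\tau^{\otimes(m+1)}$. Directly, $\mathbb E_qj=0$ and $\mathbb E_qj^2\le m$. By Fact 2(a), (b) and the Efron–Stein inequality,
$$\mathbb E_pj_+^2\le\mathbb E(\lambda_1-m/d)^2\le5m.$$
Use $|p-q|\le2|\sqrt p-\sqrt q|\sqrt{\max(p,q)}$ and Cauchy–Schwarz to get
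$$\sum(p-q)j\le\sum(p-q)_+\,j_++\sum(q-p)_+\,j_-\le2\|\sqrt p-\sqrt q\|_2\sqrt{6m}.$$
Finally, $\|\sqrt p-\sqrt q\|_2^2\le D(p\|q)\le D(\omega\|\tau^{\otimes(m+1)})$. ∎

*Proof of Proposition 3.* Put $\gamma_{st}=\mathbb E\operatorname{tr}[(\psi^Y_s-\tau)(\psi^Y_t-\tau)]$. Then $\gamma_{tt}\le1$, and $\gamma_{st}=\operatorname{tr}[\omega^c(\mathsf F_{st}-1/d)]$ whenever $s\le c<t$. Spreading each pair over the cuts that separate it gives
$$\sum_{s<t}\gamma_{st}=\sum_c\sum_{t>c}\sum_{s\le c}\frac{\gamma_{st}}{t-s}.$$
Fix $c$ and $t=c+u$. By Lemma 6 and data processing, $\sum_{c-m<s\le c}\gamma_{st}\le5\sqrt{mI_{c,t}}$ for all $m\le c$. Summation by parts bounds the innermost sum by
$$5\sqrt{I_{c,t}}\sum_{m\ge1}\frac{\sqrt m-\sqrt{m-1}}{u+m-1}\le5\sqrt{I_{c,t}}\int_0^\infty\frac{dx}{\sqrt x\,(u+x)}=5\pi\sqrt{I_{c,t}/u}.$$
By Cauchy–Schwarz and Lemma 5, each cut contributes at most $5\pi\sqrt{k\ln2\cdot\ln(en)}$. Since $10\pi\sqrt{\ln2}<27$, the claim follows. ∎

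## IV. Results: The contraction bound for long streams

Unconstrained measurements have $\mathbb E\|\Sigma\|_F^2\le nd$, so Proposition 3 says nothing once $k\log n\ge d^2$. The next theorem covers that regime.

**Theorem 7.** In the full model, every $k$-qubit protocol satisfies $\|H\|_*\le Cnd^2g(n)$, where
$$g(n)=\min\Big\{\sqrt{(k+1)\log2n},\ (k+1)\log^3(d\log2n)\Big\}.$$

We derive the second bound from a classical statement.

**Definition 8 (Stream with leakage $\ell$).** Let $\xi_1,\dots,\xi_N$ be independent 1-subgaussian vectors in $\mathbb R^M$, and let $Y=(Y_1,\dots,Y_N)$ be jointly distributed with them. They form a stream with leakage $\ell$ if, for every cut $c$:

1. $\xi_{>c}$ is independent of $(\xi_{\le c},Y_{\le c})$;
2. the conditional law of $(\xi_{>c},Y_{>c})$ given $(\xi_{\le c},Y_{\le c})$ is at most $e^\ell Q_c(\cdot\mid Y_{\le c})$, for some probability kernel $Q_c$.

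Write $G_A=\sum_{s\in A}\xi_s$.

**Proposition 9.** Let $M\ge3$ and $N=2^L\ge2$. Suppose that a stream with leakage $\ell$ satisfies $\mathbb E|\mathbb E[\xi_s\mid Y,\xi_{-s}]|^2\le f$ for all $s$, where $\xi_{-s}$ denotes all the other inputs. Then
$$\mathbb E\big|\mathbb E[G_{[N]}\mid Y]\big|^2\le CN\big(f+\sqrt M(\ell+1)\log^2(ML)\big).$$

### A. From copies to a classical stream

*Proof of Theorem 7 from Proposition 9.* Proposition 3 gives the first bound, and also the second when $n\le d^2$. Otherwise add ignored copies, at most doubling $n$, so that $n=Nd^2$ with $N=2^L\ge2$. Group the copies into $N$ *units* of $d^2$ copies each.

Consider the measurement of Fact 2(c) on one unit, with outcome $\Xi=d^2(\hat\rho-\tau)$. Permutation-invariant operators are determined by their expectations in the states $\rho^{\otimes d^2}$. Unbiasedness therefore implies that, for any state $\psi$ of the unit, the mean of $\Xi$ is $\sum_t(\psi_t-\tau)$.

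Draw $\Xi_1,\dots,\Xi_N$ independently from the outcome law under $\tau^{\otimes d^2}$. As unit $s$, feed the protocol the normalized effect of the outcome $\Xi_s$, and let $Y_s$ now denote its outcomes on that unit. Each unit is maximally mixed on average, so $Y$ has law $p$. Given $Y$, the $\Xi_s$ are distributed as the outcomes of measuring $\psi^Y$. Hence
$$\Sigma=\mathbb E\Big[\sum_s\Xi_s\Bigm|Y\Big].$$

By Fact 2(b), (c) and McDiarmid's inequality, $\Pr(\|\Xi_s\|>r)\le(2d)^{-6}$ for $r=Cd\sqrt{\log d}$. Also $\|\Xi_s\|_F^2\le4d^5$ always. Set
$$\xi_s=\sigma^{-1}\,\Xi_s\,\mathbf 1\{\|\Xi_s\|\le r\},\qquad\sigma^2=Cr^2/d=O(d\log d).$$
The errors $\Xi_s-\sigma\xi_s$ are independent and have second moment at most 1. They are centered, being traceless and unitarily invariant. The map $U\mapsto\operatorname{tr}(AU\Lambda U^\dagger)$ is $2\|\Lambda\|\|A\|_F$-Lipschitz, so $\xi_s$ is 1-subgaussian by Fact 2(d).

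Property 1 of Definition 8 is clear. Every memory state is at most $2^k$ times the maximally mixed state. So Property 2 holds with $\ell=k\ln2$, where $Q_c$ is the law of the future when the memory is replaced by the maximally mixed state.

Given $\Xi_{-s}$, the experiment is a $k$-qubit protocol on the $d^2$ copies of unit $s$. Its first step simulates the earlier units and its last step the later ones. Proposition 3 therefore gives $\sigma^2f\le Cd^2\sqrt{(k+1)\log d}$. Now Proposition 9 yields
$$\mathbb E\|\Sigma\|_F^2\le2N+CN\big(\sigma^2f+\sigma^2d\,(k+1)\log^2(dL)\big)\le Cn(k+1)\log^3(d\log2n).$$
The theorem follows from (1). ∎

### B. Splitting the cross terms by scale

We now prove Proposition 9. Its left side is at most $NM$, so assume $\ell\le\sqrt M$. Put
$$\beta=(ML)^{-2},\qquad h=\lceil\log(M^3L^4)\rceil,\qquad R=2^h.$$

A *node* of level $j\in\{0,\dots,L-1\}$ is a dyadic interval $B\subset[N]$ of length $2^j$. Let $B^-$ be the preceding interval of that level, which is empty for the first node. Let $B^+$ be the next interval of that level if $B$ is a left child, and the union of the next two if $B$ is a right child, intersected with $[N]$.

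Every pair $(s,t)$ with $t\ge s+2$ lies in exactly one product $B^-\times B^+$. The relevant level is the highest at which $s$ and $t$ lie in distinct, non-adjacent intervals. We write $\mathbb E_j$ for the average over the nodes of level $j$.

*Revealing inputs.* Start by knowing $Y$. In one *epoch*, visit all nodes in order of increasing level, and from left to right within a level. At node $B$, toss a fresh public coin that shows heads with probability $\beta$. On heads, reveal $\xi_{B^-}$. Run $ML$ epochs.

The quantity
$$\sum_j2^{-j}\,\mathbb E_j\,\mathbb E\Big[\big|\mathbb E[G_{B^-}\mid\cdot\,]\big|^2+\big|\mathbb E[G_{B^+}\mid\cdot\,]\big|^2\Big]$$
increases as information is revealed, and it is at most $3ML$. So in some epoch it increases by at most 3. Fix that epoch. Let $\mathcal G$ be the information at its start, and $\mathcal F_B$ the information just before the coin of $B$ is tossed in it. Define
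$$\Gamma_B=|B|^{-1}\,\mathbb E\big\langle\mathbb E[G_{B^-}\mid\mathcal F_B],\ \mathbb E[G_{B^+}\mid\mathcal F_B]\big\rangle.$$
By orthogonality of martingale increments, replacing each $\mathcal F_B$ by $\mathcal G$ changes $\sum_j\mathbb E_j\Gamma_B$ by at most $3/2$.

A given input is revealed in $\mathcal G$ with probability at most $ML^2\beta=1/M$. Hence $\mathbb E|\mathbb E[\xi_s\mid\mathcal G]|^2\le f+1$. Expand the square and bound the adjacent pairs by the diagonal terms. This gives
$$\mathbb E\big|\mathbb E[G_{[N]}\mid Y]\big|^2\le\mathbb E\big|\mathbb E[G_{[N]}\mid\mathcal G]\big|^2\le3N(f+2)+2N\sum_j\mathbb E_j\Gamma_B.\tag{3}$$

*Decoupling.* Let $\mu_B$ be the conditional law of $\xi_{B^-}$ given $\mathcal F_B$. For $c\in B$, let $\mathcal L_{B,c}\subset\mathcal F_B$ be generated by the coins tossed so far, by $Y_{\le c}$, and by the revealed inputs at positions at most $c$. Let $\nu_{B,c}$ be the conditional law of $\xi_{B^-}$ given $\mathcal L_{B,c}$.

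Given $\mathcal F_B$, draw $u$ and $u'$ independently from the conditional laws of $G_{B^-}$ and $G_{B^+}$. Let $\pi$ be the joint law of $(u,u')$, and let $\pi_0$ be the product of its marginals. Set
$$t_B=d_{\rm TV}(\pi,\pi_0),\qquad d_B=D(\pi\|\pi_0).$$
By Property 1, $u'$ is independent of $\mathcal L_{B,c}$. So if $u$ is drawn using $\nu_{B,c}$ in place of $\mu_B$, the pair has law $\pi_0$. By convexity, for every $c\in B$,
$$t_B\le\mathbb E\,d_{\rm TV}(\mu_B,\nu_{B,c}),\qquad d_B\le\mathbb E\,D(\mu_B\|\nu_{B,c}).\tag{4}$$

Let $z=\langle u,u'\rangle/(|B|\sqrt M)$, so that $\Gamma_B=\sqrt M\,\mathbb E_\pi z$. Under $\pi_0$, subgaussianity gives $\mathbb Ez=0$ and
$$\mathbb Ee^{\pm z/2}\le\mathbb Ee^{|u|^2/(4|B|M)}\le\big(1-\tfrac1{2M}\big)^{-M/2}\le\sqrt2.$$

Put $\Theta=2\ln(2L)$, and write $z=z_0+z_1-z_2$ with $z_1=(z-\Theta)_+$ and $z_2=(-z-\Theta)_+$. The bounded part satisfies $\mathbb E_\pi z_0-\mathbb E_{\pi_0}z_0\le2\Theta t_B$. The entropy inequality gives $\mathbb E_\pi z_1\le2d_B+2\sqrt2e^{-\Theta/2}$. Also $\mathbb E_{\pi_0}z_2\le2\sqrt2e^{-\Theta/2}$. Thus
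$$\Gamma_B\le\sqrt M\,\big(2\Theta\,t_B+2d_B+3/L\big).\tag{5}$$

**Lemma 10 (Leaks at separated scales add).** If $j_1<\dots<j_m$ are levels with consecutive differences at least $2h$, then
$$\sum_i\mathbb E_{j_i}d_B\le\ell+1,\qquad\sum_i\mathbb E_{j_i}t_B\le3\ell+2.$$

Apply the lemma to each residue class of levels modulo $2h$, and substitute into (5) and (3). Since $h$ and $\Theta$ are $O(\log(ML))$, this proves Proposition 9.

*Remark.* Pinsker's inequality alone would give only $\sum_i\mathbb E_{j_i}t_B\lesssim\sqrt{m\ell}$. The removal of $m$ is what produces the square-root law.

### C. Planting a path of fluctuations

*Proof of Lemma 10.* For $c\in[N]$, let $B_i=B_i(c)$ be the node of level $j_i$ that contains $c$.

**Step 1: a product inequality.** Let $O_i\ge0$ be a function of $\xi_{B_i^-}$ and of the data in $\mathcal F_{B_i}$. Suppose that $\int O_i\,d\nu_{B_i,c}=1$ for every value of these data. We claim that whenever the coins at $B_1,\dots,B_{m-1}$ are heads,
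$$\mathbb E\Big[\prod_iO_i\Bigm|\text{coins}\Big]\le e^\ell.\tag{6}$$

By Property 2, at the price of a factor $e^\ell$ we may draw $(\xi_{>c},Y_{>c})$ from $Q_c$. Then fix $Y$ and $\xi_{>c}$. The remaining inputs have their original conditional law given $Y_{\le c}$. The factors $O_1,\dots,O_{m-1}$ depend on them only through inputs revealed before $B_m$. Given those, $O_m$ integrates to one. Repeating with $O_{m-1},\dots,O_1$ proves (6).

The same domination shows that $\mu_B\ll\nu_{B,c}$ almost surely. Taking $O_i=d\mu_{B_i}/d\nu_{B_i,c}$ and applying Jensen's inequality gives, on the same event,
$$\sum_i\mathbb E\big[D(\mu_{B_i}\|\nu_{B_i,c})\mid\text{coins}\big]\le\ell.\tag{7}$$
With $m=1$, this bounds each single term by $\ell$ for all values of the coins.

**Step 2: a planted path is undetectable.** Let $W_i(c)\in[0,3/2]$ be functions of $\xi_{B_i^-}$ and $\mathcal F_{B_i}$ with $\int W_i(c)\,d\mu_{B_i}=1$. Put
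$$Z_i(c)=\beta^{-1}\,\mathbf 1\{\text{heads at }B_i\}\,W_i(c).$$
This factor is known once $B_i$ has been visited. It has conditional mean one given $\mathcal F_{B_i}$ and is at most $3/(2\beta)$. Hence $\prod_iZ_i(c)$ is the density of a probability measure $P_c$.

Let $i\ge2$, and let $V$ be a dyadic interval of level at least $j_{i-1}+h$. Write $\bar Z$ for the average of $\prod_{i'<i}Z_{i'}(c)$ over $c\in V$. We bound its second moment using two independent cuts $c,c'\in V$.

Suppose they share exactly $a$ of their lowest $i-1$ nodes. Take conditional expectations in reverse order of visit. An unshared node contributes 1 and a shared node at most $3/(2\beta)$. The cuts share at least $a$ nodes with probability at most $R^{-a}$. Since $\beta R\ge ML^2\ge3$,
$$\mathbb E(\bar Z-1)^2\le\sum_{a\ge1}\Big(\frac3{2\beta R}\Big)^a\le\frac3{ML^2}.$$
Now let $V\subseteq B$, where $B$ has level $j_i$, and let $\phi\in[0,1]$ be $\mathcal F_B$-measurable. The factors $Z_i,\dots,Z_m$ integrate out, so
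$$\frac1{|V|}\sum_{c\in V}\mathbb E_{P_c}\phi=\mathbb E[\bar Z\phi]\ge\mathbb E\phi-\epsilon,\qquad\epsilon:=\frac1{L\sqrt M}.\tag{8}$$
For $i=1$ we simply have $\mathbb E_{P_c}\phi=\mathbb E\phi$.

**Step 3: the divergences.** Take $W_i=1$, so that $P_c$ only forces the coins on the path to be heads. The quantity $\mathbb E[D(\mu_B\|\nu_{B,c})\mid\text{coins}]$ is the mutual information between $\xi_{B^-}$ and $\mathcal F_B$ conditional on $\mathcal L_{B,c}$. It is therefore non-increasing in $c$.

Let $\phi_B\in[0,\ell]$ be its value at $c=\max B$. Then $\mathbb E\phi_B\ge d_B$ by (4), and $\sum_i\mathbb E_{P_c}\phi_{B_i}\le\ell$ by (7). Average over $c$ and use (8) with $V=B$. We get
$$\sum_i\mathbb E_{j_i}d_B\le\ell+m\ell\epsilon\le\ell+1.$$

**Step 4: the total variation distances.** Let $\Delta_i=d_{\rm TV}(\mu_{B_i},\nu_{B_i,c})$, and let $A_i$ be the set on which $d\mu_{B_i}/d\nu_{B_i,c}>1$. Take
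$$O_i=1+\tfrac12\big(\mathbf 1_{A_i}-\nu_{B_i,c}(A_i)\big),\qquad W_i=\frac{O_i}{1+\Delta_i/2}.$$
These satisfy the hypotheses of Steps 1 and 2. By (6), $\mathbb E_{P_c}\prod_i(1+\Delta_i/2)\le e^\ell$. Since $\ln(1+x/2)\ge x/3$ on $[0,1]$, Jensen's inequality gives
$$\sum_i\mathbb E_{P_c}\Delta_i\le3\ell.\tag{9}$$

For $i=1$, (4) gives $\mathbb E_{P_c}\Delta_1\ge t_{B_1}$. For $i\ge2$, split a node $B$ of level $j_i$ into $R$ equal windows $V$. Each window has level at least $j_{i-1}+h$. Put
$$\phi_V=\min_{c\in V}d_{\rm TV}(\mu_B,\nu_{B,c}),\qquad I_V=\mathbb E\,D(\nu_{B,\max V}\|\nu_{B,\min V}).$$
The measures $\nu_{B,c}$ form a martingale in $c$, so $d_{\rm TV}(\nu_{B,c},\nu_{B,\min V})$ is a submartingale on $V$. By Doob's $L^2$ inequality and Pinsker's inequality, its maximum has expectation at most $\sqrt{2I_V}$. With (4), this gives $\mathbb E\phi_V\ge t_B-\sqrt{2I_V}$.

By the chain rule and (7), $\sum_VI_V\le\ell$. Applying (8) in each window now yields
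$$\frac1{|B|}\sum_{c\in B}\mathbb E_{P_c}\Delta_i\ge t_B-\sqrt{2\ell/R}-\epsilon.$$
Average (9) over $c$. As $m\epsilon\le1$ and $m\sqrt{2\ell/R}\le1$, the second claim follows. ∎

## V. A protocol with weak squeezing at many scales

The next result measures arbitrary observables jointly. The numbers $s_a$ trade meter noise against back-action.

**Proposition 11.** Let $w\ge\max(2,M)$. Let $X_1,\dots,X_M$ be Hermitian with $\|X_a\|\le w$, and let $s_a\in[1/w,w]$. For $T=2^L$ with $L\ge C\log w$, there is a protocol on $T$ copies with
$$k=O\Big(\Big(\frac{M\log^2w}{L}+L\Big)\log(ML+1)\Big)\tag{10}$$
whose output $\hat x\in\mathbb R^M$ has the following properties.

(i) The bias $\rho\mapsto\mathbb E\hat x_a-\operatorname{tr}\rho X_a$ is $1/w$-Lipschitz in nuclear norm.

(ii) For every state $\rho$ and unit vector $v$, with $\Omega_{ab}=\operatorname{Im}\operatorname{tr}(\rho X_aX_b)$,
$$T\operatorname{Var}(v\cdot\hat x)\le\operatorname{Var}_\rho(v\cdot X)+\frac12\sum_as_av_a^2+\frac12\sum_a\frac{(\Omega v)_a^2}{s_a}+\frac1w.$$

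*Proof.* We first analyze an ideal protocol and then compress its memory.

*The meters.* Give copy $t$ a meter $L^2(\mathbb R^M)$, with coordinates $p_{t,a}$ and operators $q_{t,a}=i\,\partial/\partial p_{t,a}$. Let $\delta=w^{-C_1}$ for a large constant $C_1$, and put
$$R_a=\frac1{2\delta^2s_a},\qquad b_a=R_a^{1/L}.$$
Taking $C$ large in terms of $C_1$ ensures $1\le b_a\le1.02$. Let $\Pi_j$ project $\mathbb R^T$ onto the vectors that are constant on dyadic intervals of length $2^j$. Define
$$K_a=I+\sum_{j=1}^L(b_a^j-b_a^{j-1})\,\Pi_j.$$
Then $\|K_a\|=R_a$ and $K_a\mathbf 1=R_a\mathbf 1$. The diagonal entries of $K_a$ are at most $1+\frac{b_a-1}{2-b_a}\le2$.

Prepare the meters in the state $\Phi$, the square root of the density under which the vectors $(p_{t,a})_t\sim\mathcal N(0,K_a)$ are independent. In step $t$, apply $e^{-i\delta P_t}$ to meter $t$ and copy $t$, where $P_t=\sum_ap_{t,a}X_a$. Then measure the $q_{t,a}$. Output $\hat x_a=(\delta T)^{-1}\sum_tq_{t,a}$.

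*Mean and variance.* Let $A=v\cdot X$ and $A(P)=\int_0^1e^{iu\delta P}Ae^{-iu\delta P}du$. By Duhamel's formula, $v\cdot\hat x$ corresponds in the Heisenberg picture to the observable
$$Q+\frac1T\sum_tA(P_t)^{(t)},\qquad Q=\frac1{\delta T}\sum_{t,a}v_aq_{t,a},$$
where the superscript marks the copy acted on. We have $\|A(P)-A\|\le\delta\|P\|\|A\|$ and $\mathbb E\|P_t\|^2\le2w^4$. So the bias is a linear functional of $\rho$ of norm at most $\delta w^{O(1)}$. Here and below, the exponent in $w^{O(1)}$ does not depend on $C_1$.

The function $\Phi$ is real and $Q\Phi$ is imaginary, so the two terms of the observable have zero symmetrized covariance. The first has variance
$$\|Q\Phi\|^2=\frac1{4\delta^2T^2}\sum_av_a^2\,\mathbf 1^TK_a^{-1}\mathbf 1=\frac1{2T}\sum_as_av_a^2.$$
The second is diagonal in $p$. With $\varphi(p_t)=\operatorname{tr}\rho A(P_t)$, its variance is
$$\frac1{T^2}\sum_t\mathbb E\operatorname{Var}_\rho A(P_t)+\frac1{T^2}\operatorname{Var}\sum_t\varphi(p_t).$$
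The first part is at most $(\operatorname{Var}_\rho A+\delta w^{O(1)})/T$.

For the second part, $\partial_a\varphi(0)=\frac{i\delta}2\operatorname{tr}\rho[X_a,A]=-\delta(\Omega v)_a$. All second derivatives of $\varphi$ are bounded by $4\delta^2w^2\|A\|$. The linear part of $\sum_t\varphi(p_t)$ therefore has variance
$$\delta^2T\sum_aR_a(\Omega v)_a^2=\frac T2\sum_a\frac{(\Omega v)_a^2}{s_a}.$$
By the Gaussian Poincaré inequality, the remainder has variance at most $\max_aR_a\cdot T\delta^4w^{O(1)}\le T\delta^2w^{O(1)}$. For $C_1$ large, the ideal protocol thus satisfies (i) and (ii) with $1/(2w)$ in place of $1/w$.

*Compression.* Appendix A constructs a state $\Phi'$ with $\|\Phi-\Phi'\|\le T^{-11}$ that can be emitted one meter at a time from a memory of size (10). The actual protocol uses $\Phi'$, and it outputs $0$ if $|\hat x|>T^4$.

For every input on $T$ copies, the ideal protocol has $\mathbb E|\hat x|^2\le4w^3\le T$. So the cutoff moves the mean by at most $T^{-3}$, and the change of meter state moves it by at most $2T^{-7}$. The total change in each coordinate is $\operatorname{tr}(F\rho^{\otimes T})$ for an operator $F$ with $\|F\|\le2T^{-3}$. This is $2T^{-2}$-Lipschitz in $\rho$.

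Similarly, the second moment of $v\cdot\hat x$ about its ideal mean grows by at most $T^{-6}+4T^{-3}$. Both errors are within the remaining $1/(2w)$. ∎

## VI. Applications

### A. The Holevo bound

**Theorem 12.**

(a) Consider any model, let $\eta\in(0,1]$, and put $w=2M\kappa/\eta$. For $n\ge w^C$ there is a protocol of cost at most $(1+\eta)C_{\rm H}$ with
$$k=O\Big(\sqrt M\log^2w+\frac{M\log^3w}{\log n}\Big).$$

(b) In the full model, every $k$-qubit protocol has cost at least $c\,C_{\rm H}\,d/g(n)$. In particular, cost $O(C_{\rm H})$ requires
$$k+1=\Omega\Big(\frac{\sqrt M}{\log^3(M\log2n)}+\frac M{\log2n}\Big).$$

*Proof.* (a) Rescale the parameters so that $C_{\rm H}=1$, and let $X$ be a minimizer. Rotate them so that $\Omega\Omega^T=\operatorname{diag}(\sigma_a^2)$ with $\sigma_a\ge0$. Then $\|\Omega\|_*=\sum_a\sigma_a\le1$.

Apply Proposition 11 with $s_a=\sigma_a+\eta/M$ and
$$L=\big\lfloor\min\{\log(\eta n/2),\ C\sqrt M\log w\}\big\rfloor.$$
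This gives the stated memory. Summing (ii) over the coordinate vectors yields
$$T\operatorname{tr}\operatorname{Cov}\hat x\le\operatorname{tr}\operatorname{Re}Z+\sum_a\sigma_a+\eta=1+\eta.$$
By (i), the Jacobian $J$ of $\theta\mapsto\mathbb E\hat x$ satisfies $\|J-I\|\le M\kappa/w=\eta/2$. The Cramér–Rao inequality $\operatorname{Cov}\hat x\succeq JH^{-1}J^T$ shows that one block has cost $1+O(\eta)$.

Repeat the block $\lfloor n/T\rfloor$ times, reusing the memory. Fisher information adds, and at most $\eta n/2$ copies go unused. Rescaling $\eta$ by a constant completes the proof.

(b) Use $\operatorname{tr}H^{-1}\ge M^2/\|H\|_*$, Theorem 7 and $C_{\rm H}=M/d$. ∎

### B. Tomography

**Theorem 13.** Let $d\ge2$ and $\varepsilon\le1/2400$.

(a) Tomography is possible with $O(d^2/\varepsilon^2)$ copies and
$$k=O\Big(d\log^2d+\frac{d^2\log^3d}{\log(1/\varepsilon)}\Big).$$

(b) Every $k$-qubit protocol for tomography uses $\Omega\big(d^3/(\varepsilon^2g(d^3/\varepsilon^2))\big)$ copies. In particular, $O(d^2/\varepsilon^2)$ copies require
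$$k+1=\Omega\Big(\frac d{\log^3(d\log(1/\varepsilon))}+\frac{d^2}{\log(d/\varepsilon)}\Big).$$

*Proof.* Part (b) is proved in Appendix B. In (a), if $\varepsilon\ge d^{-C}$, use the algorithm of [11] on blocks of $d^2$ copies.

Otherwise let $n=\lceil Cd^2/\varepsilon^2\rceil$. Apply Proposition 11 to an orthonormal basis of all Hermitian matrices, with
$$s_a=1/d,\qquad w=d^3,\qquad L=\lfloor\min\{\log n,\ Cd\log d\}\rfloor.$$
This gives the stated memory. Regard the output as a matrix, and let $\bar x$ be its average over $\lfloor n/T\rfloor$ blocks. Write $\mathbb E\bar x=\mu(\rho)$, $\Delta=\bar x-\mu(\rho)$ and $\sigma=(\rho+\tau)/2$.

For Hermitian $A=v\cdot X$ with $\|A\|_F=1$, we have $|\Omega v|^2=\frac14\|[\rho,A]\|_F^2\le\operatorname{tr}\rho^2A^2$. Since $\rho\preceq(d\rho^2+\tau)/2$, the right side of (ii) is at most
$$\operatorname{tr}\big[(d\rho^2+2\tau)A^2\big]\le8d\operatorname{tr}\sigma^2A^2.$$
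At least $n/2$ copies are used. So in an eigenbasis of $\sigma$ we get $\mathbb E|\Delta_{ij}|^2\le8d(\sigma_i^2+\sigma_j^2)/n$.

Write $\|\Delta\|_*=\operatorname{tr}\Delta U$ for a Hermitian unitary $U$. As $\sum_{ij}\frac{\sigma_i+\sigma_j}2|U_{ij}|^2=1$, Cauchy–Schwarz gives
$$\mathbb E\|\Delta\|_*^2\le\sum_{ij}\frac{2\,\mathbb E|\Delta_{ij}|^2}{\sigma_i+\sigma_j}\le\frac{32d^2}n.$$
By (i), the map $\rho\mapsto\mu(\rho)-\rho$ is Lipschitz in nuclear norm with constant $d^{3/2}/w\le1/2$. Output a state $\hat\rho$ that minimizes $\|\mu(\hat\rho)-\bar x\|_*$. Then $\|\hat\rho-\rho\|_*\le4\|\Delta\|_*$, and Markov's inequality finishes the proof. ∎

## VII. Future directions

Our lower bound loses a power of $\log\log n$. It therefore does not give a bound of order $\sqrt M$ in the limit $n\to\infty$ with $M$ fixed, and we do not know whether the loss can be removed. We have also not determined the exact tradeoff between memory and copies below the threshold at very high precision. Finally, we have not bounded the gate complexity of our protocol.

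## Appendix A. Compressing the meter state

*Correlations across a cut.* Fix $a$ and a cut $c$, and drop the index $a$. Let $K^0$ be $K$ with the terms of the dyadic intervals that straddle the cut removed. Each side of the cut is a disjoint union of maximal dyadic intervals, at most one per level. For such an interval $B$ of level $i$ we have $K^0\mathbf 1_B=b^i\mathbf 1_B$.

Subscripts 1 and 2 denote the two sides. The matrix $(K^0_{11})^{-1/2}K_{12}(K^0_{22})^{-1/2}$ is supported on the vectors $\mathbf 1_B/\sqrt{|B|}$, so it has rank at most $L$. Its entry for levels $i$ and $i'$ is nonnegative and at most
$$(2/b)^{(i+i')/2}\sum_{j>\max(i,i')}(b-1)b^{j-1}2^{-j}=\frac{b-1}{2-b}\,(b/2)^{|i-i'|/2}.$$
Its row and column sums are at most $7(b-1)$, and hence so is its norm. Moreover $K_{11}\succeq K^0_{11}$ and $K_{22}\succeq K^0_{22}$. So the two sides have at most $L$ nonzero canonical correlations, each at most
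$$7(b-1)\le\min\{1/2,\ C\log w/L\}.$$

*Schmidt coefficients.* Invertible linear changes of variables on either side act as local unitaries. They turn $\Phi$ into a tensor product of unentangled factors and at most $ML$ square roots of bivariate normal densities.

By Mehler's formula, a factor with correlation $\varrho=2z/(1+z^2)$, where $0\le z\le\varrho$, has squared Schmidt coefficients $(1-z^2)z^{2m}$ for $m\ge0$. The Schmidt weights of $\Phi$ are thus the law of a tuple of at most $ML$ independent geometric variables. For $z\le1/2$ we have $\mathbb E2^m\le e^{2z^2}$. The sum of the tuple therefore exceeds $m_0$ with probability at most
$$2^{-m_0}\exp(CM\log^2w/L).$$
This is at most $T^{-24}/4$ for some $m_0=O(M\log^2w/L+L)$. There are at most $D_0=(ML+1)^{m_0}$ tuples with sum at most $m_0$. Hence there is a projector $\Pi^c$ on the first $c$ meters, of rank at most $D_0$, with $\|(I-\Pi^c)\Phi\|\le T^{-12}/2$.

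*Sequential preparation.* Let $\Phi'$ be the normalization of $\Pi^1\Pi^2\cdots\Pi^{T-1}\Phi$. Telescoping gives $\|\Phi-\Phi'\|\le T^{-11}$. The projectors applied after $\Pi^c$ act to the left of cut $c$, so $\Phi'$ has Schmidt rank at most $D_0$ at every cut.

Let $\mathcal Q_t$ be the support of its marginal on the meters after $t$. Then $\dim\mathcal Q_t\le D_0$, $\mathcal Q_0$ is spanned by $\Phi'$, and $\mathcal Q_{t-1}\subseteq L^2(\mathbb R^M)\otimes\mathcal Q_t$. These inclusions are isometries that emit one meter at a time, from a memory of $\lceil\log D_0\rceil$ qubits. ∎

## Appendix B. Proof of Theorem 13(b)

*Other base points.* Suppose $\rho\succeq\tau/2$, and write $\rho+\Delta=\frac12(\tau+2\Delta)+\frac12\rho'$ for a fixed state $\rho'$. Revealing which component each copy came from can only increase the Fisher information.

Given these choices, the protocol can prepare the copies of $\rho'$ itself and merge those steps into neighboring ones. What remains is a $k$-qubit protocol on at most $n$ copies of $\tau+2\Delta$. So Theorem 7 holds at $\rho$, with a constant four times larger.

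*A prior.* On the traceless Hermitian matrices with $\|X\|<1$, take the density proportional to $\det(I-X^2)^{d+1}$, and write it as $e^{-V}$. Put $W=\operatorname{tr}[X^2(I-X^2)^{-1}]$. Then
$$\langle X,\nabla V\rangle=2(d+1)W,\qquad\langle X,\nabla W\rangle\le2W+2W^2.$$
The density vanishes to order $d+1\ge3$ at the boundary. The divergence theorem therefore applies to $e^{-V}X$ and $e^{-V}WX$. It gives $\mathbb EW=(d-1)/2$ and $2d\,\mathbb EW^2\le(M+2)\mathbb EW$, so that $\mathbb EW^2\le d^2/4$.

The Laplacian of $V$ is at most
$$(d+1)\big[(\operatorname{tr}(I-X)^{-1})^2+(\operatorname{tr}(I+X)^{-1})^2\big]\le4(d+1)(d+W)^2.$$
One more integration by parts shows that $\mathbb E|\nabla V|^2$ equals the mean of the Laplacian. It is therefore at most $14d^3$.

*Conclusion.* We may assume that the protocol uses at most $d^3/\varepsilon^2$ copies. Repeat it a constant number of times, and select an estimate within $2\varepsilon$ of more than half of the estimates. This gives trace distance at most $3\varepsilon$, except with probability $1/400$. Let $n$ be the total number of copies.

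Take $\rho_X=(I+rX)/d$ with $r=1200\varepsilon\le1/2$. Let $\hat X$ be a point of the closed support for which $\rho_{\hat X}$ is closest to the estimate in nuclear norm. On success, $\|\hat X-X\|_*\le12\varepsilon d/r$. Always $\|\hat X-X\|\le2$. Hence
$$\mathbb E\|\hat X-X\|_F^2\le24\varepsilon d/r+4d/400=0.03\,d.$$
The Fisher information about $X$ has trace at most $Cr^2n\,g(n)$. The van Trees inequality [21] gives
$$\mathbb E\|\hat X-X\|_F^2\ge\frac{M^2}{14d^3+Cr^2n\,g(n)}.$$
If $Cr^2n\,g(n)\le d^3$, the right side is at least $3d/80>0.03\,d$, a contradiction. So $n\,g(n)=\Omega(d^3/\varepsilon^2)$. Since $g(n)=O(g(d^3/\varepsilon^2))$, the claim follows. ∎
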